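# Majorizing measures and dual Sudakov minoration for log-concave vectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We extend Talagrand's majorizing measure theorem, in its comparison form, from Gaussian vectors to symmetric log-concave vectors in $\mathbb R^n$. The loss is $O(\log\log n)$ in general. It is dimension-free under a doubling condition, and for all linear images of log-concave product measures. We also prove the generalized dual Sudakov conjecture of Mendelson, Milman and Paouris in full.

## 1. Introduction

For a random vector $X$ and a bounded set $T\subset\mathbb R^n$, write $w_X(T)=\mathbb E\sup_{t\in T}\langle t,X\rangle$. Let $\Lambda_X(t)=\log\mathbb Ee^{\langle t,X\rangle}$. Write $Y\le_{cx}X$ if $\mathbb EF(Y)\le\mathbb EF(X)$ for all convex $F$. The letter $C$ denotes universal constants.

### Known results

For a centered Gaussian vector $G$, Talagrand [T] proved that $w_G(T)$ is comparable to the Fernique–Talagrand functional $\mathcal M(T,d)$. Zadik [Za] gave a Bayesian proof and named dependent log-concave vectors as a major open direction. The strongest comparison form of the theorem is due to Liu [Li] and van Handel [vH] (see also [ST]):
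$$\Lambda_Y\le\Lambda_G\quad\Longrightarrow\quad Y\le_{cx}CG. \tag{1}$$

Beyond the Gaussian case, the best results I know are the following.

* For independent coordinates, suprema are characterized by the Bernoulli theorem [BL, LZ] and its extension to log-concave tails [HWW].
* Pathak and Zhivotovskiy [PZ] bound $w_X(T)$ below by $\mathcal M(T,d)$ when translates of $X$ satisfy a quadratic relative entropy bound.
* Sudakov minoration for log-concave vectors was conjectured in [La], and its dual form in [MMP]. A proof of the former for unconditional vectors is proposed in [BMM]. The paper [MMP] treats the dual form for special bodies, including ellipsoids and cubes.
* Zhang [Zh] proved the comparison of weak and strong moments for log-concave vectors.
* By Eldan–Lehec [EL] and Bizeul–Klartag [BK], there is $L_n\le C\log^C(n+2)$ such that
$$L_n^{-1}\,\mathbb E\|G\|\le\mathbb E\|\xi\|\le L_n\,\mathbb E\|G\|. \tag{2}$$
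Here $\xi$ is any centered log-concave vector in $\mathbb R^n$, $G$ is centered Gaussian with the same covariance, and $\|\cdot\|$ is any gauge, not necessarily even.

### New results

From now on $X$ is a symmetric log-concave vector in $\mathbb R^n$ with law $\mu$, and $X'$ is an independent copy. We write $\Lambda=\Lambda_X$, and $\Lambda^*$ for its Legendre transform.

The functional $\mathcal M(T,d)$ cannot describe $w_X(T)$. For $T=\{e_1,\dots,e_n\}$ it has order $\sqrt{\log n}$, while $w_X(T)$ has order $1$ for the cube and $\log n$ for exponential coordinates. We use instead the optimal union bound
$$\mathcal M_X(T)=\inf\Big\{a+\int\mathbb E(\langle u,X\rangle-r)_+\,dm(u,r)\Big\}.$$
The infimum is over $a\in\mathbb R$ and finitely supported positive measures $m$ that *majorize* $T$, meaning
$$\sup_{t\in T}\langle t,x\rangle\le a+\int(\langle u,x\rangle-r)_+\,dm(u,r)\qquad\text{for all }x.$$
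This functional involves only the tails of individual linear forms.

**Theorem 1.** *Define $\kappa$ by any of the following that applies:*

* *(a) $\kappa=C\log\log(n+15)$, for arbitrary $X$;*
* *(b) $\kappa=C\log R$, if $R\ge2$ and $\Lambda^*(2v)\le R\Lambda^*(v)$ for all $v$;*
* *(c) $\kappa=C$, if $X$ is a linear image of a vector with independent symmetric log-concave coordinates.*

*Then every random vector $Y$ satisfies*
$$\Lambda_Y\le\Lambda_X\quad\Longrightarrow\quad Y\le_{cx}\kappa X, \tag{3}$$
*and every bounded $T$ satisfies*
$$\kappa^{-1}\mathcal M_X(T)\le w_X(T)\le\mathcal M_X(T). \tag{4}$$

The hypothesis of (3) is necessary up to the factor $\kappa$. Each of (b) and (c) contains (1), and our proof does not use Talagrand's theorem. For general $X$ and $Y$, I know of no earlier bound better than a power of $n$, even for norms.

Let $Z_p$ be the body with support function $t\mapsto\|\langle t,X\rangle\|_p$. Let $N(A,B)$ be the least number of translates of $B$ that cover $A$.

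**Theorem 2.** *For every symmetric convex body $B$, every $v\in\mathbb R^n$ and every $p\ge1$,*
$$\mathbb P(X+X'\in v+8B)\ge e^{-\Lambda^*(v)}\mu(B),\qquad N(Z_p,32B)\le\frac{e^p}{\mu(B)}.$$
*In particular, $N\big(Z_p,\,64\,\mathbb E\|X\|_B\cdot B\big)\le2e^p$.*

The last inequality is the conjecture of [MMP].

**Corollary 3.**

1. *If a centered Gaussian vector $G$ with canonical metric $d$ satisfies $\Lambda_G\le\Lambda_X$, then $w_X(T)\ge\mathcal M(T,d)/(C\kappa)$.*
2. *Let $S=\sum_{i\le N}\varepsilon_iv_i$ be a Bernoulli sum in a normed space. If $Y$ is a symmetric random vector in a finite-dimensional subspace and $\|\varphi(Y)\|_p\le\|\varphi(S)\|_p$ for all functionals $\varphi$ and all even $p$, then $Y\le_{cx}CS$.*
3. *If $p\ge1$, $|T|\ge e^p$, and $\|\langle s-t,X\rangle\|_p\ge A$ for all distinct $s,t\in T$, then $w_X(T)\ge A/(C\log^3(n+1))$.*

Part 1 extends the lower bound of [T, Za] under a condition on one-dimensional marginals. This condition is weaker than that of [PZ], although [PZ] does not need log-concavity. Part 2 gives $\mathbb E\|Y\|\le C\,\mathbb E\|S\|$, the comparison conjectured by Oleszkiewicz for weakly dominated Bernoulli sums (see [BL]). I am not aware of an earlier proof. The point is that the $v_i$ may be linearly dependent.

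I do not know whether the factor $\log\log n$ in (a), or the logarithms in part 3, can be removed.

## 2. Notation and standard facts

After restricting to a subspace, we may assume that $\mu$ has a density. A *test function* is a convex Lipschitz function. We write
$$g^s(x)=\tfrac12\big(g(x)+g(-x)\big),\qquad \mathcal L_\nu[g(x)]=-\log\int e^{-g(x)}\,d\nu(x).$$
Relative entropy is denoted by $D$ and mutual information by $I$. If $g$ is convex and $g(0)=0$, then $g(rx)\le rg(x)$ for $r\in[0,1]$. We also use the following facts.

**Gibbs' inequality.** We have $\mathcal L_\nu[g]\le\int g\,d\lambda+D(\lambda\|\nu)$, with equality for $\lambda\propto e^{-g}\nu$. Taking $g$ linear shows that $\Lambda^*(b)\le D(\lambda\|\mu)$ when $\lambda$ has barycenter $b$. Likewise, if $\Lambda_Y\le\Lambda$, then
$$\mathbb E\,\Lambda^*(\mathbb E[Y\mid J])\le I(J;Y). \tag{5}$$

**Data processing.** For any event $A$,
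$$D(Q\|P)\ge Q(A)\log\frac1{P(A)}-\log2. \tag{6}$$

**Prékopa–Leindler.** Let $\nu$ be log-concave, and let $c_i\ge0$ sum to $1$. If $g(\sum c_ix_i)\le\sum c_ig_i(x_i)$ for all $x_i$, then $\mathcal L_\nu[g]\le\sum c_i\mathcal L_\nu[g_i]$. Hence $y\mapsto\mathcal L_\nu[H(y,x)]$ is convex when $H$ is jointly convex. If $\nu$ and the convex function $g$ are even, this gives Anderson's inequality $\mathcal L_\nu[g(x)]\le\mathcal L_\nu[g(x+y)]$.

## 3. A substitute for the Cameron–Martin inequality

**Proposition 4.** *For every test function $g$ and every $v\in\mathbb R^n$,*
$$\mathcal L_{\mu*\mu}[g(x-v)]\le\mathcal L_\mu[g^s(8x)]+\Lambda^*(v).$$

The idea is that averaging independent copies does not decrease small-ball probabilities, while it multiplies the gain from an exponential tilt.

*Proof.* We start with a classical peakedness inequality [OT], proved by the rotation argument of [SSZ]. Let $W,W'$ be i.i.d. and log-concave, and let $\phi$ be even and convex. Given $W+W'$, the vector $(W-W')/2$ is symmetric and log-concave, and $W$ is a translate of it. Anderson's inequality gives
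$$\mathbb Ee^{-\phi(W)}\le\mathbb Ee^{-\phi((W-W')/2)}.$$
Apply this once more, to $(W-W')/2$. If $S,S'$ are independent and each is a sum of two independent copies of $W$, we obtain
$$\mathbb Ee^{-\phi(W)}\le\mathbb Ee^{-\phi((S-S')/4)}. \tag{7}$$

Put $\rho=\mu*\mu$, $\phi(x)=g^s(8x)$, $m=\mathcal L_\mu[\phi]$ and $h(v)=\mathcal L_\rho[g(x-v)]$. Either $h\equiv-\infty$ and we are done, or $h$ is finite and convex. By Legendre duality, it suffices to prove
$$h^*(t)\ge\Lambda(t)-m\qquad\text{for all }t. \tag{8}$$

Suppose first that $\mu$ has compact support. Let $W$ have law $e^{\langle t,x\rangle-\Lambda(t)}\mu(dx)$. By symmetry,
$$\mathbb Ee^{-\phi(W)}=e^{-\Lambda(t)}\,\mathbb E\big[e^{-\phi(X)}\cosh\langle t,X\rangle\big]\ge e^{-\Lambda(t)-m}.$$
The law of $S$ is $e^{\langle t,x\rangle-2\Lambda(t)}\rho(dx)$. So by (7), some value $w$ of $S'$ satisfies
$$\int e^{\langle t,x\rangle-g^s(2(x-w))}\,d\rho(x)\ge e^{\Lambda(t)-m}.$$
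Normalize the measure in this integral to a probability measure $\nu$, and let $\xi,\xi'$ be independent with law $\nu$. The equality case of Gibbs' inequality gives
$$\mathbb E\langle t,\xi\rangle-\mathbb Eg^s(2(\xi-w))-D(\nu\|\rho)\ge\Lambda(t)-m.$$
On the other hand, $\xi-\xi'$ is symmetric and $g^s$ is even and convex, so
$$\mathbb Eh(\xi')\le\mathbb Eg(\xi-\xi')+D(\nu\|\rho)\le\mathbb Eg^s(2(\xi-w))+D(\nu\|\rho).$$
Thus $h^*(t)\ge\mathbb E[\langle t,\xi'\rangle-h(\xi')]\ge\Lambda(t)-m$.

For general $\mu$, condition on the centered ball $B_r$ of radius $r$, and let $h_r,\Lambda_r,m_r$ be the resulting objects. Since $h\le h_r-2\log\mu(B_r)$, we have
$$h^*(t)\ge\Lambda_r(t)-m_r+2\log\mu(B_r).$$
Letting $r\to\infty$ proves (8). ∎

**Proof of Theorem 2.** Take $g=L\operatorname{dist}(\cdot,8B)$ in Proposition 4 and let $L\to\infty$. This gives the first inequality.

Now use the packing argument of Pajor and Talagrand. At most $e^p/\mu(B)$ sets $v+8B$ with $\Lambda^*(v)\le p$ can be disjoint. Hence that many translates of $16B$ cover $\{\Lambda^*\le p\}$.

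It remains to show that $Z_p\subset2\{\Lambda^*\le p\}$. Since $|y|^p\le(p/e)^pe^{|y|}$, the bound $\Lambda(t)\le p$ implies $\|\langle t,X\rangle\|_p\le2p$. By rescaling and convexity, $\|\langle t,X\rangle\|_p\le2\max(p,\Lambda(t))$ for all $t$. Therefore $\Lambda^*(z/2)\le p$ for $z\in Z_p$.

The last assertion follows from Markov's inequality. ∎

## 4. The extremal argument

Say that $\mu$ has property $\mathsf S(\alpha,K)$, where $\alpha,K\ge1$, if
$$\mathcal L_\mu[g^s(x/\alpha)]\le\int g(x-b)\,d\lambda(x)+K\,D(\lambda\|\mu) \tag{9}$$
for every test function $g$ and every probability measure $\lambda$ with $d\lambda/d\mu$ bounded. Here $b$ is the barycenter of $\lambda$. The inequality is unaffected by adding an affine function to $g$.

**Proposition 5.** *Property $\mathsf S(\alpha,K)$ implies (3) with $\kappa=176\,\alpha\log_2(2K)$.*

*Proof.* Let $\rho$ be the law of $(X+X')/(8\alpha)$. Let $F$ be a test function and $w\in\mathbb R^n$. Apply Proposition 4 to $x\mapsto F(b+w+x/(8\alpha))$ with $v=8\alpha(b+w)$, and then apply (9) to $x\mapsto F(b+w+x)$. This gives
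$$\mathcal L_\rho[F]\le\int F(x+w)\,d\lambda+K\,D(\lambda\|\mu)+\Lambda^*\big(8\alpha(b+w)\big). \tag{10}$$

The hypothesis $\Lambda_Y\le\Lambda$ forces $\mathbb EY=0$, and it passes to conditional expectations of $Y$. By martingale convergence, we may assume that $Y$ takes finitely many distinct values $y_j$, not all zero, with probabilities $\pi_j>0$.

*Step 1: the largest dominated multiple of $Y$.* Consider all couplings of $X$ with a label $J\sim\pi$. The arrays $(\mathbb E[X\mid J=j])_j$ form a convex set $\mathcal K$ containing $0$. It lies in the subspace $\{(z_j):\sum\pi_jz_j=0\}$, and it is compact by weak-$*$ compactness in $L^\infty(\mu)$.

Let $c\ge0$ be maximal with $(cy_j)\in\mathcal K$. Then $c'Y\le_{cx}X$ for $0\le c'\le c$, so we must bound $c$ from below.

Take a supporting hyperplane to $\mathcal K$ at $(cy_j)$ within the subspace. It gives vectors $\theta_j$, not all zero, with $\sum\pi_j\theta_j=0$ and
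$$W:=\max_{J\sim\pi}\mathbb E\langle\theta_J,X\rangle=\sum_j\pi_j\langle\theta_j,cy_j\rangle.$$
We have $W>0$. To see this, use the coupling $\mathbb P(J=j\mid X)=\pi_j\big(1+\epsilon\langle\theta_j,X\rangle/(1+|X|)\big)$ with $\epsilon$ small.

*Step 2: choosing an information scale.* For $q\ge0$, define
$$P(q)=\max\{\mathbb E\langle\theta_J,cY\rangle:\ J\sim\pi,\ I(J;Y)\le q\},\qquad\Delta(q)=W-P(q).$$
Since $(cy_j)\in\mathcal K$, every coupling $(J,Y)$ extends to a Markov chain $J\to Y\to X$ with $\mathbb E[X\mid Y]=cY$. Hence $\Delta\ge0$.

The function $P$ is concave, nondecreasing and, by compactness, continuous. Also $\Delta(0)=W>0$, and $\Delta(q)=0$ once $q$ exceeds the entropy of $\pi$.

Put $\gamma=1/\log_2(2K)$, and choose $q>0$ maximizing $q^\gamma\Delta(q)$. With $q_0=q/(2K)$, we get
$$\Delta(q_0)\le2\Delta(q),\qquad\Delta(q)-\Delta(2q)\ge(1-2^{-\gamma})\Delta(q)\ge\tfrac\gamma2\Delta(q)>0. \tag{11}$$

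Put $\beta=5/\gamma$, and suppose for contradiction that
$$8\alpha c(1+2\beta)\le\tfrac12. \tag{12}$$

*Step 3: two couplings.* Let $J_0$ attain $P(q_0)$, and extend it to a chain $J_0\to Y\to X$ as above. Let $\lambda_j$ be the law of $X$ given $J_0=j$. Its barycenter is $b_j=c\,\mathbb E[Y\mid J_0=j]$.

Let $J_1$ attain $P(2q)$, and put $u_j=c\,\mathbb E[Y\mid J_1=j]$. Data processing gives
$$K\sum_j\pi_jD(\lambda_j\|\mu)\le Kq_0=q/2.$$
Convexity of $\Lambda^*$, together with (5) and (12), gives
$$\sum_j\pi_j\Lambda^*\big(8\alpha(b_j+\beta u_j)\big)\le8\alpha c(q_0+2\beta q)\le q/2.$$
So by (10), any test functions $F_j$ satisfy
$$\sum_j\pi_j\mathcal L_\rho[F_j]\le\sum_j\pi_j\int F_j(x+\beta u_j)\,d\lambda_j+q. \tag{13}$$

*Step 4: dual potentials.* Let $\tau$ be a supergradient of $P$ at $q$. It is positive because $P(q)<W$. We claim that there are numbers $a_j,a_j'$ with $\sum\pi_ja_j=\sum\pi_ja'_j=0$ such that
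$$f(x)=\max_j\big(\langle\theta_j,x\rangle-a_j\big),\qquad\tilde f(u)=\tau\log\sum_j\pi_je^{(\langle\theta_j,u\rangle-a'_j)/\tau}$$
satisfy
$$\mathbb Ef(X)=W,\qquad\mathbb E\tilde f(cY)=P(q)-\tau q.$$

For the second identity, maximize $\mathbb E\langle\theta_J,cY\rangle-\tau\,\mathbb ED(P_{J|Y}\|\pi)$ over labels $J$ with a prescribed law. The value is a concave function of that law, and equals $P(q)-\tau q$ at $\pi$. Take $a'$ to be a supergradient at $\pi$. Subtracting $\mathbb Ea'_J$ removes the constraint on the law, and the unconstrained maximum is $\mathbb E\tilde f(cY)$. The first identity follows in the same way, with $X$ in place of $cY$ and no entropy term.

Now define
$$\ell_j(z)=\frac{\langle\theta_j,z\rangle-a_j-\beta a'_j}{\beta\tau},\qquad\Phi=\log\sum_j\pi_je^{\ell_j},\qquad F_j=\Phi-\ell_j.$$
Since $\sum\pi_je^{-F_j}=1$, Jensen's inequality shows that the left side of (13) is nonnegative.

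For the right side, note that $\Phi(x+\beta u)\le f(x)/(\beta\tau)+\tilde f(u)/\tau$. We have $\sum\pi_j\lambda_j=\mu$, and $\tilde f$ is convex. Hence
$$\sum_j\pi_j\int\Phi(x+\beta u_j)\,d\lambda_j\le\frac W{\beta\tau}+\frac{P(q)}\tau-q.$$
By the choice of $J_0$ and $J_1$,
$$\sum_j\pi_j\int\ell_j(x+\beta u_j)\,d\lambda_j=\frac{P(q_0)}{\beta\tau}+\frac{P(2q)}\tau.$$
Substituting into (13) gives
$$\beta\big(\Delta(q)-\Delta(2q)\big)\le\Delta(q_0).$$
By (11), this forces $\beta\le4/\gamma$, a contradiction. So (12) fails, and $c>\gamma/(176\alpha)$. ∎

## 5. Verifying property $\mathsf S$

Fix $\lambda$ as in (9), with barycenter $b$, and put $\delta=D(\lambda\|\mu)$.

### 5.1 Two lemmas

The first lemma follows from Zhang's interpolation and resampling argument [Zh], which he credits in part to [HWW]. We include the proof.

**Lemma 6.** *For every test function $g$,*
$$\mathbb E\inf_z\big\{g((X-z)/2)+\Lambda^*(z)\big\}\le\int g(x-b)\,d\lambda+2\delta.$$

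*Proof.* The infimum equals $\sup_\theta\{\langle\theta,X\rangle-g^*(2\theta)-\Lambda(\theta)\}$. By monotone convergence, it suffices to bound the expectation of the expression in braces when $\theta$ is a finite-valued random vector coupled with $X$.

Fix the law of $\theta$. Let $P_\nu(a)$ be the supremum of $\mathbb E\langle\theta,\xi\rangle$ over couplings with $\xi\sim\nu$ and $I(\theta;\xi)\le a$. For $\delta'>\delta$, we claim that
$$P_\mu(a)+P_\lambda(a')\le P_\mu(\eta)+P_\lambda(\eta),\qquad\eta=(a+a'+\delta')/2. \tag{14}$$

Take couplings $(\theta,\xi)$ and $(\theta,\xi')$ admissible for the two terms on the left. Given $\theta$, couple $\xi$ and $\xi'$ by optimal transport, and put $Z=(\xi+\xi')/2$. Displacement convexity of $D(\cdot\|\mu)$ [Mc] gives
$$I(\theta;Z)\le\mathbb ED(P_{Z|\theta}\|\mu)\le\eta.$$
Draw a fresh sample $\theta'$ from the posterior of $\theta$ given $Z$. Then $\mathbb E\langle\theta',\xi+\xi'\rangle=\mathbb E\langle\theta,\xi+\xi'\rangle$. Both $I(\theta';\xi)$ and $I(\theta';\xi')$ are at most $\eta$. This proves (14).

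Sum (14) over $a=(j+3)\delta'$ and $a'=j\delta'$, for $j\ge0$. We obtain
$$P_\mu(\infty)\le P_\mu(2\delta')+2\big(P_\lambda(\infty)-P_\lambda(0)\big).$$
The first term on the right is at most $\mathbb E\Lambda(\theta)+2\delta'$, by Gibbs' inequality. The second is the supremum of $\mathbb E\langle2\theta,\xi'-b\rangle$ over couplings with $\xi'\sim\lambda$, so it is at most $\mathbb Eg^*(2\theta)+\int g(x-b)\,d\lambda$. Let $\delta'\downarrow\delta$. ∎

For a test function $\psi$, put
$$s=\mathcal L_\mu[4\psi^s(x/2)],\qquad\Gamma=\int\psi(2(x-b))\,d\lambda.$$
Both are finite, and neither changes when a linear function is added to $\psi$.

**Lemma 7.** *Let $\rho$ be a probability measure, $A_0\in\mathbb R$ and $A_1>0$. Suppose that*
$$\mathcal L_\rho[(\psi+\ell)(x-z)]\le A_0+A_1\Lambda^*(z)$$
*for all $z$ and all linear $\ell$. Then $s\le2A_0+2\Gamma+4A_1\delta$.*

*Proof.* The function
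$$H(y,y')=\mathcal L_\mu\big[2\psi((y+x)/2)+2\psi((y'-x)/2)\big]$$
is finite, convex and symmetric in its two arguments. So it has a subgradient of the form $(a,a)$ at the origin. After subtracting $\langle a,\cdot\rangle$ from $\psi$, we have $H\ge H(0,0)=s$.

Let $U(x)=-\log\int e^{-2\psi((y+x)/2)}\,d\rho(y)$. By Fubini's theorem and Jensen's inequality,
$$e^{-s}\ge\iint e^{-H}\,d\rho\,d\rho=\mathbb Ee^{-U(X)-U(-X)}\ge e^{-2\mathbb EU(X)}.$$
Since $2\psi((y+x)/2)\le\psi(y+z)+\psi(x-z)$, the hypothesis gives
$$U(x)\le A_0+\inf_z\{\psi(x-z)+A_1\Lambda^*(z)\}.$$
Lemma 6 with $g(x)=\psi(2x)/A_1$ now yields $\mathbb EU(X)\le A_0+\Gamma+2A_1\delta$. ∎

### 5.2 Case (a): $\mathsf S(16,\,CL_n^4)$

We may assume $g\ge g(0)=0$. Put $\bar g=\int g(x-b)\,d\lambda$, and let $\delta_0$ be a small universal constant.

*Suppose $\delta\ge\delta_0$.* Fix $r>\bar g$, and let $\|\cdot\|$ be the gauge of $\{g\le r\}$. Then $\|x\|\le1+g(x)/r$, so $\int\|x-b\|\,d\lambda\le2$.

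The point $b$ is interior to the support of $\mu$. So we can choose $t$ such that the log-concave law
$$\lambda'\propto e^{\langle t,x\rangle-\delta\|x-b\|}\mu$$
has barycenter $b$. Comparing $\lambda'$ with $\lambda$ in Gibbs' inequality gives
$$D(\lambda'\|\mu)+\delta\int\|x-b\|\,d\lambda'\le3\delta.$$

Let $\bar\xi$ be the average of $k=\lceil144L_n^4\rceil$ independent samples from $\lambda'$. The vectors $\pm\sqrt k(\bar\xi-b)$ are centered and log-concave, with the same covariance as $\lambda'$. Two applications of (2) give
$$\mathbb E\big(\|\bar\xi-b\|+\|b-\bar\xi\|\big)\le6L_n^2/\sqrt k\le\tfrac12.$$
Hence $g^s(\bar\xi-b)\le r$ with probability at least $1/2$.

Let $\mu_k$ be the law of the average of $k$ independent copies of $X$. By (6),
$$\mu_k\{x:g^s(x-b)\le r\}\ge e^{-6k\delta-2}.$$
Apply Anderson's inequality and let $r\downarrow\bar g$. This gives $\mathcal L_{\mu_k}[g^s]\le\bar g+6k\delta+2$.

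The Cramér transform of $\mu_k$ is $k\Lambda^*$. So Proposition 4, applied to $\mu_k$, verifies the hypothesis of Lemma 7 with
$$\psi(x)=g(x/8),\qquad\rho=\mu_k*\mu_k,\qquad A_0=\bar g+6k\delta+2,\qquad A_1=k.$$
Since $\Gamma\le\bar g/4$, we conclude that
$$\mathcal L_\mu[4g^s(x/16)]\le\tfrac52\bar g+16k\delta+4.$$
Replacing $g$ by $g/4$ gives (9) with $\alpha=16$ and $K=16k+4/\delta_0$.

*Suppose $\delta<\delta_0$.* Put $\varphi=d\lambda/d\mu$. Since $\delta=\int(\varphi\log\varphi-\varphi+1)\,d\mu$, we have $\mu\{\varphi<1/2\}\le7\delta$. So the symmetric set $A=\{x:\varphi(x)\ge\frac12,\ \varphi(-x)\ge\frac12\}$ satisfies
$$\mu(A)\ge1-14\delta,\qquad\int_Ag(x-b)\,d\mu\le2\bar g.$$

Let $t$ be a subgradient of $g$ at $b$. Then $g(x-b)\ge g(b)$ on $E=\{x:\langle t,x\rangle\ge2\langle t,b\rangle\}$.

We claim that $\mu(E)\ge\frac12-C\sqrt\delta$. This is trivial if $t=0$. Otherwise, let $\sigma^2$ be the variance of $\langle t,X\rangle$. This log-concave variable has density at most $1/\sigma$, and $\Lambda(rt)\le Cr^2\sigma^2$ for $|r|\sigma\le1/C$. Thus $\Lambda^*(b)\le\delta$ implies $|\langle t,b\rangle|\le C\sigma\sqrt\delta$, and the claim follows.

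For small $\delta_0$ we get $\mu(A\cap E)\ge1/4$, and therefore $g(b)\le8\bar g$. Now
$$g(x/16)\le\tfrac1{16}\big(g(x-b)+g(b)\big).$$
So the mean of $g^s(x/16)$ under $\mu(\cdot\mid A)$ is at most $(4\bar g+8\bar g)/16\le\bar g$. Gibbs' inequality gives
$$\mathcal L_\mu[g^s(x/16)]\le\bar g-\log\mu(A)\le\bar g+28\delta.\qquad∎$$

### 5.3 Case (b): $\mathsf S(4,R^6)$

Let $\psi$ be a test function with $\psi(0)=0$, so that $\Gamma\ge0$. Let $\rho$ be the law of $(X+X')/2$. Put $\psi_1(x)=\frac12\psi(2x)$ and $\psi_2(x)=8\psi(x/8)$. By convexity,
$$\psi\big(\tfrac{15}{16}x_1+\tfrac1{16}x_2\big)\le\tfrac12\psi\big(\tfrac{15}8x_1\big)+\tfrac12\psi\big(\tfrac18x_2\big)\le\tfrac{15}{16}\psi_1(x_1)+\tfrac1{16}\psi_2(x_2). \tag{15}$$

Gibbs' inequality for $\lambda\otimes\lambda$ gives
$$\mathcal L_\rho[\psi_1(x-b)]\le\Gamma/2+2\delta.$$
Proposition 4, rescaled, and Jensen's inequality give
$$\mathcal L_\rho[\psi_2(x-v)]\le\mathcal L_\mu[8\psi^s(x/2)]+\Lambda^*(2v)\le2s+\Lambda^*(2v).$$
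For $v=16z-15b$, the doubling condition gives
$$\Lambda^*(2v)\le\tfrac12\Lambda^*(64z)+\tfrac12\Lambda^*(64b)\le\tfrac12R^6\big(\Lambda^*(z)+\delta\big).$$

Put $A_1=R^6/32$. By (15) and the Prékopa–Leindler inequality,
$$\mathcal L_\rho[\psi(x-z)]\le\tfrac12\Gamma+\tfrac18s+(2+A_1)\delta+A_1\Lambda^*(z).$$
The same bound holds for $\psi+\ell$ with $\ell$ linear. Lemma 7 yields
$$s\le\tfrac14s+3\Gamma+(4+6A_1)\delta,$$
so $s\le4\Gamma+R^6\delta$. This is (9) for $g(x)=4\psi(2x)$, with $\alpha=4$. ∎

### 5.4 Case (c): $\mathsf S(C,24)$

Property $\mathsf S$ passes to linear images: compose both $g$ and $d\lambda/d\mu$ with the linear map. So we may assume that the coordinates $X_i$ are independent, with densities $f_i$ scaled so that $f_i(0)=1$.

Put $M=(X+X')/2$ and $V=(X-X')/2$. Let $\eta_m$ be the law of $V$ given $M=m$. It is a product of symmetric log-concave laws, with densities proportional to $f_i(m_i+x)f_i(m_i-x)$.

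*Step 1: a one-dimensional estimate.* Let $0<\epsilon\le1/100$. We find an interval $E_i(\epsilon)$ with two properties:

* $\mathbb P(M_i\notin E_i(\epsilon))\le6\epsilon$;
* given $M_i=m\in E_i(\epsilon)$, the variable $|V_i|$ stochastically dominates $\epsilon^5|X_i|$.

Drop the index $i$. Let $a=\sup\{x:f(x)\ge\epsilon\}$, so that $a\le1/(2\epsilon)$. Take $E(\epsilon)=\{|m|<a-\epsilon\}$.

Log-concavity gives $f(a+x)\le\epsilon f(x)$ for almost every $x>0$. Hence $\mathbb P(|X|\ge a-\epsilon)\le3\epsilon$, which proves the first property.

For $m\in E(\epsilon)$ we have $|m|/(1-\epsilon^2)<a$. Therefore
$$f(m+x)f(m-x)\ge f(|m|+|x|)^2\ge\epsilon^2f(x/\epsilon^2).$$
In particular, the normalizing constant of the conditional density lies in $[\epsilon^4,1]$. Writing $\bar F(u)=\mathbb P(|X|>u)$, we obtain
$$\mathbb P(|V|>u\mid M=m)\ge\max\big\{1-2u\epsilon^{-4},\ \epsilon^4\bar F(u/\epsilon^2)\big\}.$$

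By log-concavity, $\bar F(u+r)\le e^{-2r}\bar F(u)$ for $u,r\ge0$. For $u\le\epsilon^4/4$, the first term is therefore at least $\bar F(u/\epsilon^5)$. For larger $u$, the second term is at least $\bar F(u/\epsilon^5)$, because $e^{-1/(4\epsilon)}\le\epsilon^4$. This proves the second property.

*Step 2: conditioning on the midpoint.* Let $Q$ be the law under which $(X,X')\sim\lambda\otimes\lambda$. Put $\delta_i=D(Q_{M_i}\|\mathbb P_{M_i})$. Since $\mathbb P_M$ is a product measure, $\sum\delta_i\le2\delta$.

Take $\epsilon_i=e^{-2\delta_i}/100$. By (6), $Q(M_i\in E_i(\epsilon_i))\ge1/2$. By random thinning, choose a random set
$$J\subset\{i:M_i\in E_i(\epsilon_i)\}\quad\text{with}\quad Q(i\in J)=\tfrac12\text{ for every }i.$$

Let $\Omega=\operatorname{diag}(\epsilon_i^5)$, and let $x_I$ denote the projection of $x$ onto the coordinates in $I$. Define
$$H(m,x)=\tfrac12\big(g(m-b+x)+g(m-b-x)\big),\qquad F_I(m)=\mathcal L_\mu[H(m,\Omega x_I)].$$
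The function $H$ is jointly convex and even in $x$, so each $F_I$ is convex.

We have $F_J(M)\le\mathcal L_{\eta_M}[H(M,x)]$. This is Kanter's peakedness argument [K]: replace the coordinates one at a time, using Step 1. At each replacement, the integral of $e^{-H}$ over the other coordinates is even and log-concave, hence nonincreasing in $|x_i|$.

Put $\bar g=\int g(x-b)\,d\lambda=\mathbb E_QH(M,V)$. Also put $p_I=Q(J=I)$ and $m_I=\mathbb E_Q[M\mid J=I]$. Jensen's inequality, Gibbs' inequality and the chain rule give
$$\sum_Ip_IF_I(m_I)\le\mathbb E_Q\mathcal L_{\eta_M}[H(M,x)]\le\bar g+2\delta.$$

*Step 3: recombining the coordinates.* Since $\sum p_Im_I=b$, any points $x^I\in\mathbb R^I$ satisfy
$$2g^s\Big(\tfrac12\Omega\sum_I2p_Ix^I\Big)\le\sum_I2p_IH(m_I,\Omega x^I).$$
For each $i$, the weights $2p_I$ with $I\ni i$ sum to $1$. So we can apply the one-dimensional Prékopa–Leindler inequality to each coordinate in turn. This is the coordinate case of Barthe's reverse Brascamp–Lieb inequality, and it yields
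$$\mathcal L_\mu[2g^s(\Omega x/2)]\le\sum_I2p_IF_I(m_I)\le2\bar g+4\delta.$$
Replacing $g$ by $g/2$ gives $\mathcal L_\mu[g^s(\Omega x/2)]\le\bar g+4\delta$.

Finally, by unimodality, the density of $10^{-10}X_i$ is at least $e^{-10\delta_i}$ times that of $\epsilon_i^5X_i$. Hence (9) holds with $\alpha=2\cdot10^{10}$ and $K=24$. ∎

## 6. Completion of the proofs

**Proof of Theorem 1.** Proposition 5 and Section 5 give (3). The upper bound in (4) is immediate.

For the lower bound, consider the space of continuous functions of at most linear growth. Let $\mathsf p(F)$ be the infimum of $\mathbb E\Phi(X)$ over all majorants $\Phi\ge F$ of the form used to define $\mathcal M_X$. The functional $\mathsf p$ is finite and sublinear.

Put $h_T=\sup_{t\in T}\langle t,\cdot\rangle$. By the Hahn–Banach theorem, there is a linear functional $L\le\mathsf p$ with $L(h_T)=\mathsf p(h_T)=\mathcal M_X(T)$. It is positive and satisfies $L(1)=1$. Moreover,
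$$L\big((|x|-r)_+\big)\le\sum_i\mathbb E(|X_i|-r/n)_+\longrightarrow0\qquad(r\to\infty).$$
By the Riesz representation theorem, $L(F)=\mathbb EF(Y)$ for some random vector $Y$.

Since $L\le\mathsf p$, we have $\mathbb E(\langle u,Y\rangle-r)_+\le\mathbb E(\langle u,X\rangle-r)_+$ for all $u$ and $r$. Integrating against $e^r\,dr$ gives $\Lambda_Y\le\Lambda_X$. By (3),
$$\mathcal M_X(T)=\mathbb Eh_T(Y)\le\kappa\,w_X(T).\qquad∎$$

**Proof of Corollary 3.** Part 1 follows from (3) with $Y=G$ and Talagrand's theorem.

For part 2, let $U_i$ be independent and uniform on $[-1,1]$. Then $U_i\le_{cx}\varepsilon_i\le_{cx}2U_i$. So $X=2\sum U_iv_i$ satisfies $\Lambda_Y\le\Lambda_S\le\Lambda_X$ and $X\le_{cx}2S$. Now apply Theorem 1(c).

For part 3, we may assume that $T$ is finite and that $B=\operatorname{conv}(T-T)$ is full-dimensional. Put $w=w_X(T)$ and $l=\log(n+1)$. Theorem 2 gives $N(Z_q,128wB^\circ)\le2e^q$ for $q\ge1$.

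E. Milman's duality theorem [Mi] implies that
$$N(B_1,B_2)\le N\big(B_2^\circ,\,B_1^\circ/(Cl)\big)^{Cl^2}$$
for symmetric convex bodies $B_1,B_2\subset\mathbb R^n$. Hence $N(B,ClwZ_q^\circ)\le e^{C_1l^2q}$ for a universal constant $C_1$.

Take $q=\max\{1,\,p/(2C_1l^2)\}$. Then some distinct $s,t\in T$ satisfy $\|\langle s-t,X\rangle\|_q\le Clw$. This follows by pigeonhole when $q>1$, and is trivial when $q=1$. The standard inequality $\|\xi\|_p\le C(p/q)\|\xi\|_q$ for log-concave $\xi$ now gives $A\le Cl^3w$. ∎
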